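\documentclass[leqno,a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}

\newtheorem{Thx}{Theorem}
\renewcommand{\theThx}{\Alph{Thx}}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lemma}[Prop]{Lemma}
\newtheorem{Cor}[Prop]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Prop]{Remark}
\newtheorem{Question}[Prop]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\sB}{\mathscr B}
\newcommand{\sD}{\mathscr D}
\newcommand{\sS}{\mathscr S}
\newcommand{\vep}{\varepsilon}
\newcommand{\jj}{\mathbf j}

\title{Minimal self-joinings for gaps between $\sB$-free numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\sB\subset\N$ be infinite and pairwise coprime, with $\sum_{b\in\sB}1/b<\infty$. Under its Mirsky measure, the $\sB$-free system is a rotation of a compact group. We study the first return map to the event that the origin is $\sB$-free, that is, the stationary process of gaps between consecutive $\sB$-free numbers.

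We prove that for the square-free numbers this map is mixing and has minimal self-joinings of all orders. Hence it has no non-trivial factors, commutes only with its powers, and its positive powers are pairwise disjoint. The same holds whenever the counting function of $\sB$ is regularly varying with index in $(0,1/2)$, in particular for the $k$-free numbers. Different indices give disjoint systems.

As an application, the gaps following the $aj$-th and the $a'j$-th square-free numbers are asymptotically independent for $a\ne a'$, and centered local statistics of the gaps are orthogonal to all multiplicative functions bounded by $1$.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Motivation}

\paragraph{$\sB$-free systems}
Throughout, $\sB\subset\N\setminus\{1\}$ is infinite and pairwise coprime, and $\sum_{b\in\sB}1/b<\infty$. An integer is \emph{$\sB$-free} if no element of $\sB$ divides it. Let $\eta\in\{0,1\}^\Z$ be the indicator of the $\sB$-free integers. Put
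\[
G=\prod_{b\in\sB}\Z/b\Z,\qquad C=\{g\in G: g_b\neq0\text{ for all }b\in\sB\}.
\]
We embed $\Z$ diagonally in $G$ and denote Haar measure by $\PP$. The sequence $\eta$ is generic for the law of $(\mathbf 1_C(g+x))_{x\in\Z}$, called the Mirsky measure, and the resulting system is isomorphic to the rotation $g\mapsto g+1$ of $G$. For the square-free numbers this belongs to Sarnak's program \cite{Sa} and is due to Cellarosi and Sinai \cite{CS}. It was extended to the present setting in \cite{ALR}, and to sets that are not coprime by Bartnicka, Kasjan, Ku\l aga-Przymus and Lema\'nczyk \cite[Proposition E, Theorem F]{BKKL}.

\paragraph{Gaps}
Let $n_1<n_2<\dots$ be the positive $\sB$-free numbers and let $q_j=n_{j+1}-n_j$. These gaps have been studied since Erd\H os \cite{Er}, and they are one of the applications in \cite{BKKL}. The system that describes the sequence $(q_j)$ is
\[
(R,C,\nu),\qquad \nu=\PP(\,\cdot\mid C),\qquad Rg=g+\min\{x\ge1: g+x\in C\}.
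\]
We call it the \emph{gap system} of $\sB$. By the isomorphism above, it is generated by its return times. It is used in \cite{BKKL} to study the measure of maximal entropy, where what matters is that it has zero entropy.

Inducing preserves ergodicity and zero entropy, but it can change the finer properties completely. For instance, every aperiodic ergodic automorphism induces a mixing one on some specially constructed set \cite{FO}. Here the set $C$ is prescribed by arithmetic, and we ask what $R$ is.

\paragraph{Joinings}
A \emph{self-joining of order $n$} of $R$ is an $R\times\dots\times R$-invariant measure on $C^n$ with all marginals equal to $\nu$. The laws of $(R^{j_1}g,\dots,R^{j_n}g)$ are the \emph{off-diagonal} self-joinings. Following Rudolph \cite{Ru}, $R$ has \emph{minimal self-joinings of all orders} if every ergodic self-joining is, up to the order of coordinates, a product of off-diagonal ones. The classical examples are Chacon's map \cite{JRS}, mixing rank one maps \cite{Ru,Ki} and, among flows, certain horocycle flows \cite{Ra}. The rotation of $G$ is at the opposite extreme, since every element of $G$ gives an ergodic self-joining of it.

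\subsection{Main results}

Let $\sD$ be the set of products of distinct elements of $\sB$, including $1$. Write $B(x)$ and $D(x)$ for the number of elements of $\sB$ and of $\sD$ up to $x$. We call $\sB$ \emph{regular of index} $\alpha\in(0,1)$ if $B(\lambda x)/B(x)\to\lambda^\alpha$ for each $\lambda>0$. We also consider the condition
\begin{equation}\label{star}\tag{$\star$}
B(x)=o(\sqrt x)\quad\text{and}\quad D(x)=O(\sqrt x).
\end{equation}
It forces $\alpha\le1/2$, and it is automatic if $\alpha<1/2$, by \eqref{rankin} below. The set of $k$-th powers of primes is regular of index $1/k$ and satisfies \eqref{star} for every $k\ge2$.

\subsubsection{Structural results}

\begin{Thx}\label{A}
If $\sB$ is regular and satisfies \eqref{star}, then its gap system has minimal self-joinings of all orders. In particular, this holds for the square-free numbers, and for the $k$-free numbers for every $k\geq 2$.
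\end{Thx}

By the general theory of such systems (\cite{Ru} and \cite[Section 6]{JR}), we obtain:

\begin{Cor}\label{prime}
Under the assumptions of Theorem~\ref{A}, $R$ has no non-trivial proper factors, its centralizer is $\{R^j:j\in\Z\}$, and $R^a$ is disjoint from $R^{a'}$ for all distinct $a,a'\ge1$.
\end{Cor}

Thus any non-constant function of the gaps, such as their parity in the square-free case, generates the whole process.

The next result involves measure-theoretic complexity, cf.\ \cite{Fe,KT}. Say that a system $(T,Y,\lambda)$ has \emph{complexity at most} $\exp(N^{\alpha'})$ if the following holds for a family of functions $\phi\colon Y\to[-1,1]$ spanning a dense subspace of $L^2(\lambda)$. For each $\vep>0$ and infinitely many $N$ there is a set of at most $\exp(N^{\alpha'})$ vectors in $[-1,1]^N$ such that, with probability at least $1-\vep$, the vector $(\phi(T^ny))_{0\le n<N}$ is within $\ell^1$-distance $\vep N$ of one of them.

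\begin{Thx}\label{B}
Let $\sB$ be regular of index $\alpha\in(0,1)$. Then its gap system is mixing, and it is disjoint from every system of complexity at most $\exp(N^{\alpha'})$ with $\alpha'<\alpha$. Gap systems of regular sets with different indices are disjoint.
\end{Thx}

\begin{Remark}
Some growth assumption is necessary. Write $\sB=\{b_1<b_2<\dots\}$, $Q_k=b_1\cdots b_k$ and $h_k=\prod_{i\le k}(b_i-1)$. If $Q_k\sum_{i>k}1/b_i\to0$, then $R^{h_k}g=g+Q_k$ with probability tending to $1$. So $R$ is rigid. It is then not mixing, and its centralizer is uncountable.
\end{Remark}

\begin{Question}
Does Theorem~\ref{A} hold for all regular sets? Our proof uses \eqref{star} in an essential way in Section~\ref{s4}.
\end{Question}

\subsubsection{Number theoretical results}

A \emph{local statistic} of the gaps is a sequence $\phi(j)=\Phi(q_j,\dots,q_{j+k-1})$ with $\Phi\colon\N^k\to\mathbb R$ bounded. It has a mean value, which we denote by $\overline\phi$.

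\begin{Thx}\label{C}
Let $\sB$ be as in Theorem~\ref{A}, and let $\phi,\psi$ be local statistics of its gaps.
\begin{enumerate}
\item[(a)] For distinct $a,a'\ge1$, we have $\frac1N\sum_{j\le N}\phi(aj)\psi(a'j)\to\overline\phi\,\overline\psi$.
\item[(b)] For every multiplicative $u$ with $|u|\le1$, we have $\sum_{j\le N}u(j)(\phi(j)-\overline\phi)=o(N)$. Moreover, $\sum_{j\le N}\mu(j)\,(n_{j+1}-n_j)=o(N)$, where $\mu$ is the M\"obius function.
\item[(c)] If $\chi$ is a local statistic of the gaps of a regular set with a different index, then $\frac1N\sum_{j\le N}\phi(j)\chi(j)\to\overline\phi\,\overline\chi$.
\end{enumerate}
\end{Thx}

For example, the $j$-th square-free gap and the $j$-th cube-free gap are asymptotically independent.

\subsection{`Map' of the paper}

When a large modulus removes a point that the smaller moduli leave free, all later points are renumbered by one. A joining that is not a product cannot absorb such a slip. This idea comes from \cite{JRS,Ra}, where it is applied to two nearby orbits. Nearby orbits of $R$ may separate through many slips at once, so we use it differently.

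We show that the small moduli, in all coordinates of the joining together, carry too little information to predict the slips caused by large moduli. Each slip must therefore be compensated by a slip in another coordinate, and the Chinese Remainder Theorem forces the two slips to come from the same modulus. Consequently two joined orbits drift apart extremely slowly. A fourth moment estimate then shows that they differ by an integer. For this last step we use the Fourier approach to short interval counts from \cite{Ha,MV,Av,GMR}.

\begin{center}
\begin{tabular}{|c|c|c|}
\hline
\textbf{Result}&\textbf{Proof}&\textbf{Main tools}\\\hline
Theorem~\ref{A}&Sections~\ref{s4}, \ref{s5}&Corollary~\ref{list}, Proposition~\ref{match}, Lemma~\ref{integer}\\\hline
Theorem~\ref{B}&Section~\ref{s3}&Proposition~\ref{tail}\\\hline
Theorem~\ref{C}&Section~\ref{s6}&Corollary~\ref{prime}, Theorem~\ref{B}\\\hline
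\end{tabular}
\end{center}

\section{Preliminaries}
\subsection{Notation}

From now on $\sB$ is regular of index $\alpha$, and implied constants may depend on $\sB$. Standard properties of regular variation \cite[Chapter 1]{BGT} give
\begin{equation}\label{rv}
B(x)=x^{\alpha+o(1)},\qquad B(2x)-B(x)\asymp B(x),\qquad \sum_{b>x}\frac1b\asymp\frac{B(x)}x.
\end{equation}
Since $\sum_{d\in\sD}d^{-s}<\infty$ for $s>\alpha$, we have, for each fixed $k$,
\begin{equation}\label{rankin}
\#\{(d_1,\dots,d_k)\in\sD^k: d_1\cdots d_k\le x\}\le x^{\alpha+o(1)}.
\end{equation}

Intervals are intervals of integers. For $d\in\sD$, let $|g|_d$ be the least absolute value of an integer congruent to $g$ modulo $d$. We say that $b$ \emph{hits} $x\in\Z$ in $g$ if $g_b+x\equiv0\bmod b$.

For $z\le\infty$ let $C_z=\{g:g_b\ne0\text{ for all }b\le z\}$, $\delta_z=\PP(C_z)$ and $\nu_z=\PP(\,\cdot\mid C_z)$. Let $R_z$ be the first return map to $C_z$; it preserves $\nu_z$. Enumerate $\{x:g+x\in C_z\}$ as $\dots<x^z_{-1}(g)<0\le x^z_0(g)<\dots$, so that $R_z^ng=g+x_n^z(g)$ on $C_z$. Put
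\[
Z^z(g,L)=\#\{0\le x<L: g+x\in C_z\}.
\]
We omit $z$ when $z=\infty$. Note that $\nu\le\delta^{-1}\nu_z$ and $\nu_z\le\delta^{-1}\PP$.

A \emph{test function} is a function $f\colon G\to[-1,1]$ that depends on finitely many coordinates and satisfies $\int f\,d\nu=0$. Test functions and constants span a dense subspace of $L^2(\nu)$. An event depending on $N$ has \emph{overwhelming probability} if it fails with probability $O_A(N^{-A})$ for every $A$.

\subsection{The counting function}

Write $e(t)=e^{2\pi it}$. The characters of $G$ are the functions $e(\xi g)$, where
\begin{equation}\label{freq}
\xi=a/d,\qquad d\in\sD,\qquad -d/2<a\le d/2,\qquad b\nmid a\ \text{ for all }b\in\sB\text{ dividing }d.
\end{equation}
The Fourier coefficient of $\mathbf 1_{C_z}$ at $\xi$ has modulus at most $1/d$. For $z=\infty$ its modulus is $d^{-1}\prod_{b\nmid d}(1-1/b)\ge\delta/d$. Hence, in $L^2(\PP)$,
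\begin{equation}\label{fourier}
Z^z(g,L)-\delta_zL=\sum_{\xi\ne0}c_\xi e(\xi g),\qquad c_\xi=\widehat{\mathbf 1_{C_z}}(\xi)\sum_{0\le x<L}e(\xi x),
\end{equation}
and
\begin{equation}\label{coef}
|c_{a/d}|\le\min\Big(\frac Ld,\frac1{2|a|}\Big),\qquad \sum_a|c_{a/d}|^2\ll\min\Big(1,\frac Ld\Big).
\end{equation}

\begin{Lemma}\label{align}
Assume \eqref{star}, and let $y/M^{1/4}\to\infty$. Then, uniformly in $z$ and $0\le n\le3M$, with $\nu$-probability tending to $1$,
\[
|x_n(g)-n/\delta|\le y\quad\text{and}\quad |Z^z(g,x_n(g))-\delta_zn/\delta|\le y.
\]
\end{Lemma}
\begin{proof}
By \eqref{coef} and \eqref{star}, $Z^z(\cdot,L)$ has variance $O(\sqrt L)$. Since $x_n(g)<L$ if and only if $Z(g,L)>n$, Chebyshev's inequality gives the first estimate, even with $y/2$. For the second, apply Chebyshev's inequality to $Z^z(g,\lfloor n/\delta\rfloor)$ and use that $Z^z(g,\cdot)$ is $1$-Lipschitz.
\end{proof}

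\begin{Lemma}\label{unif}
Fix a test function $f$ and $\vep,\kappa>0$. With overwhelming $\PP$-probability the following holds for all $\sB'\subset\sB$ containing $\sB\cap[1,N]$ and all intervals $I\subset[0,N^2]$ with $|I|\ge N^\kappa$. The set $E$ of points of $I$ hit by no element of $\sB'$ satisfies
\[
|E|\ge\delta|I|/2\quad\text{and}\quad\Big|\sum_{x\in E}f(g+x)\Big|\le\vep|E|.
\]
\end{Lemma}
\begin{proof}
Let $\vep'>0$ be small. Fix $w$ such that $f$ depends only on the coordinates $b\le w$, and $\sum_{b>w}1/b<\vep'$. If we sift only by $b\le w$, then by periodicity $\delta_w|I|+O(1)$ points remain, and the sum of $f$ over them is $O(1)$.

The moduli $w<b\le|I|$ hit at most $2\vep'|I|$ points of $I$. Each $b>|I|$ hits at most one point, and does so with probability $|I|/b$, independently of the others. By Chernoff's inequality, these moduli hit more than $2\vep'|I|$ points with probability at most $e^{-\vep'|I|/3}$. Sum over $I$.
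\end{proof}

\section{Random deletions (proof of Theorem~\ref{B})}\label{s3}

Fix $0<\kappa<\min(\alpha,1-\alpha)/10$. Condition \eqref{star} is not used in this section.

\subsection{Correlation with a fixed sequence}

\begin{Lemma}\label{del}
Let $F\colon\Z_{\ge0}\to[-2,2]$ satisfy $|\sum_{i\in I}F(i)|\le\vep|I|+E$ for all intervals $I$. Delete each element of $\Z_{\ge0}$ independently with probability $\pi\le1/2$, and let $i_0<i_1<\dots$ be the survivors. Let $1\le H\le N$. For $n$ in an interval of length $N$ in $\Z_{\ge0}$, let $v_n\in[-1,1]$ be a function of $(i_m)_{m\le n-H}$. Then
\[
\Big|\sum_nv_nF(i_n)\Big|\le2\vep N+O\Big(H+\frac{NE}{\sqrt{H\pi}}\Big)
\]
outside an event of probability $2H\exp(-c\vep^2N/H)$, where $c>0$ is absolute.
\end{Lemma}
\begin{proof}
The terms with $n<H$ contribute $O(H)$. For $n\ge H$, the variable $i_n-i_{n-H}$ is independent of $(i_m)_{m\le n-H}$ and is a sum of $H$ independent geometric variables. Its law $p$ is log-concave, so the sets $\{p>t\}$ are intervals. By the Kolmogorov--Rogozin inequality, $\max p\ll(H\pi)^{-1/2}$. Writing $p=\int_0^{\max p}\mathbf 1_{\{p>t\}}\,dt$, we obtain
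\[
\big|\mathbb E\big(F(i_n)\mid (i_m)_{m\le n-H}\big)\big|\le\vep+O\big(E/\sqrt{H\pi}\big).
\]
Subtract these conditional expectations. In each residue class of $n$ modulo $H$, the terms then form a bounded martingale difference sequence of length at most $2N/H$. Apply Azuma's inequality to each class, with deviation $\vep N/H$.
\end{proof}

For test functions $f,f'$, write $a_n=f(R_z^ng)$ and $a'_n=f'(R_z^ng)$.

\begin{Prop}\label{tail}
Fix $f,f'$ and $\vep>0$. Let $N\log N\le z\le\infty$, and let $\mathcal W\subset[-1,1]^N$ have at most $\exp(N^{\alpha-4\kappa})$ elements. With overwhelming $\nu_z$-probability, uniformly in $z$ and $\mathcal W$, we have $|\sum_{0\le n<N}w_nu_n|\le\vep N$ for all $w\in\mathcal W$ and all of the following sequences $u$:
\begin{enumerate}
\item[(a)] $u_n=a_n$;
\item[(b)] $u_n=a_na'_{n+j}$, where $N^{1-\kappa}\le j\le2N$;
\item[(c)] $u_n=a_{n+h}a'_{n+h+j}-a_na'_{n+j}$, where $0\le h,j\le N^\kappa$.
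\end{enumerate}
\end{Prop}
\begin{proof}
It suffices to get the bound $3\vep N$. We may work under $\PP$, with $a_n=f(g+x_n^z(g))$. Let $L=\lceil10N/\delta\rceil$ and $\sS=\sB\cap(L,2L]$, and condition on all coordinates outside $\sS$.

Let $y_0<\dots<y_{N'-1}$ be the points of $[0,L)$ hit by no $b\le z$ outside $\sS$. Put $A(i)=f(g+y_i)$ and $A'(i)=f'(g+y_i)$ for $i<N'$, and $A(i)=A'(i)=0$ for $i\ge N'$. By Lemma~\ref{unif}, we may assume that $N'\ge5N$ and that $A$ and $A'$ satisfy the hypothesis of Lemma~\ref{del} with $E=2N^\kappa$. By telescoping, so does
\[
F(i)=A(i+h)A'(i+h+j)-A(i)A'(i+j)\qquad(0\le h,j\le N^\kappa).
\]

Each $b\in\sS$ hits $[0,L)$ at most once, and does so with probability at least $1/2$. So with overwhelming probability the number $k$ of these hits is between $|\sS|/4$ and $|\sS|$, and then $k=N^{\alpha+o(1)}$. Condition on $k$ as well. The hits are now $k$ independent uniform points of $[0,L)$.

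Delete the indices $i$ for which $y_i$ is hit, and let $i_0<i_1<\dots$ be the survivors. Then $a_n=A(i_n)$ and $a_n'=A'(i_n)$ for $0\le n\le4N$. In case (c) we have $u_n=F(i_n)$ for all but $O(kN^\kappa)=o(N)$ values of $n$. So we have to bound the sums
\begin{equation}\label{three}
\sum_nw_nA(i_n),\qquad \sum_nw_nA(i_n)A'(i_{n+j}),\qquad \sum_nw_nF(i_n).
\end{equation}

Replace the number of hits by a Poisson variable with mean $k$. This variable equals $k$ with probability $\gg k^{-1/2}$, so the replacement costs a factor $O(\sqrt k)$ in probability. The indices $i<N'$ are now deleted independently, with probability $\pi=1-e^{-k/L}=N^{\alpha-1+o(1)}$. Deleting the indices $i\ge N'$ in the same way does not change the sums \eqref{three}.

Apply Lemma~\ref{del} with $H=\lceil N^{1-\alpha+3\kappa}\rceil$. For the second sum take $v_{n+j}=w_nA(i_n)$, which is allowed because $j\ge H$. We have $H=o(N)$ and $E/\sqrt{H\pi}=o(1)$. The failure probability is $\exp(-N^{\alpha-3\kappa+o(1)})$, so we can sum over $w$, $h$ and $j$.
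\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Take $z=\infty$, $w\equiv1$ and $j=N$ in (b), and integrate. This gives $\int f\cdot f'\circ R^N\,d\nu\to0$, so $R$ is mixing.

Let $\rho$ be a joining of $R$ with a system $T$ of complexity at most $\exp(N^{\alpha'})$, and choose $\kappa$ with $\alpha-4\kappa\ge\alpha'$. Apply (a) to the set of vectors associated with $\phi$ and $\vep$. Along a sequence of $N$,
\[
\Big|\int f\otimes\phi\,d\rho\Big|\le\int\Big|\frac1N\sum_{0\le n<N}f(R^ng)\phi(T^ny)\Big|\,d\rho\le3\vep+o(1).
\]
Hence $\rho$ is the product measure.

It remains to show that $R$ has complexity at most $\exp(N^{\alpha'})$ for every $\alpha'>\alpha$. Let $\phi$ depend on finitely many coordinates, and let $L=\lceil2N/\delta\rceil$. With probability tending to $1$, we have $x_N(g)<L$, and the moduli $b>L$ hit at most $B(L)\log L$ points of $[0,L)$. These points and the residues $g_b$ with $b\le L$ determine $(\phi(R^ng))_{0\le n<N}$. They can be chosen in at most $\exp(N^{\alpha+o(1)})$ ways.
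\end{proof}

\subsection{Few shifts correlate with a given sequence}

\begin{Prop}\label{decor}
Fix $f,f'$ and $\vep,\beta,A>0$. There is $J$ such that the following holds for large $\ell$, for $z\ge\ell\log\ell$ and for $\mathcal W\subset[-1,1]^\ell$ with $|\mathcal W|\le\ell^A$. With $\nu_z$-probability at least $1-\beta$,
\[
\Big|\sum_{0\le n<\ell}w_na_{n+i}a'_{n+i'}\Big|\le\vep\ell\qquad\text{whenever }w\in\mathcal W,\ \ |i|,|i'|\le\ell,\ \ |i-i'|\ge J.
\]
\end{Prop}
\begin{proof}
It suffices to get the bound $3\vep\ell$, and by symmetry we may assume that $j=i'-i>0$. By stationarity, Proposition~\ref{tail} applies to windows starting at any point. For $N\ge\ell^\kappa$ we can apply it to polynomially many windows at once.

If $j\ge\ell^{1-\kappa}$, use (b) with $N=\ell$. If $\ell^\kappa\le j<\ell^{1-\kappa}$, cut the sum into windows of length $N=j$ and a remainder of length $o(\ell)$, and use (b) on each window.

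Let $J\le j<\ell^\kappa$. By (c) with $N=\ell$, we may replace $a_ma'_{m+j}$, where $m=n+i$, by
\[
u_j(m)=\frac1j\sum_{0\le h<j}a_{m+h}a'_{m+h+j}
\]
at a cost of $\vep\ell$. Call $m$ exceptional if $|u_j(m)|>\vep$ for some $j\in[J,\ell]$. By (b) with $N=j$ and $w\equiv1$, this has probability $\ll\sum_{j\ge J}j^{-2}$. If $J$ is large, Markov's inequality shows that, with probability at least $1-\beta/4$, at most $\vep\ell$ of the $m\in[-\ell,2\ell]$ are exceptional. The bound follows.
\end{proof}

\begin{Cor}\label{list}
Fix test functions $f_1,\dots,f_r$ and $\gamma,\beta>0$. There is $m$ such that the following holds for large $\ell$ and $z\ge\ell\log\ell$. Let $g^1,\dots,g^r$ be independent with law $\nu_z$, and put $a^s_n=f_s(R_z^ng^s)$. With probability at least $1-\beta$, for \emph{every} $w\in[-1,1]^\ell$ there are at most $m$ vectors $\jj\in[-\ell,\ell]^r$ with
\[
\Big|\sum_{0\le n<\ell}w_n\prod_{s=1}^ra^s_{n+j_s}\Big|\ge\gamma\ell.
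\]
\end{Cor}
\begin{proof}
Let $V_\jj=(\prod_sa^s_{n+j_s})_{0\le n<\ell}$. For each $s$, condition on the points other than $g^s$. Apply Proposition~\ref{decor} to $g^s$, taking for $\mathcal W$ the sequences $\prod_{t\ne s}a^t_{n+j_t}a^t_{n+j'_t}$. We obtain $J$ such that, with probability at least $1-\beta$,
\[
|\langle V_\jj,V_{\jj'}\rangle|\le\gamma^2\ell/2\quad\text{whenever }\|\jj-\jj'\|_\infty\ge J.
\]
Suppose that $k$ vectors $\jj$ at mutual distances at least $J$ satisfy $|\langle w,V_\jj\rangle|\ge\gamma\ell$. Add the corresponding $V_\jj$ with suitable signs. The Cauchy--Schwarz inequality gives $k^2\gamma^2\le k+k^2\gamma^2/2$, so $k\le2\gamma^{-2}$. Take $m=\lceil2\gamma^{-2}(2J)^r\rceil$.
\end{proof}

\section{Matching of large moduli (Theorem~\ref{A} -- first steps)}\label{s4}

From now on we assume \eqref{star}. For a large integer $P$, put
\[
\sB_P=\sB\cap(P,2P],\qquad\tau=\tau(P)=P/B(P).
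\]
Up to a constant factor, $\tau$ is the mean spacing between the points hit by $\sB_P$. By \eqref{star},
\begin{equation}\label{scales}
\sqrt P=o(\tau)\quad\text{and}\quad B(P)=o(\tau).
\end{equation}

\begin{Prop}\label{match}
Let $r\ge1$ and let $\rho$ be an ergodic self-joining of $R$ with coordinates $g^0,\dots,g^r$. Assume that $g^1,\dots,g^r$ are independent, and that $\int f_0\otimes\dots\otimes f_r\,d\rho\ne0$ for some test functions $f_s$. Then the proportion of $b\in\sB_P$ with
\[
\min_{1\le s\le r}|g^0-g^s|_b\le\tau(P)
\]
tends to $1$ in $\rho$-probability as $P\to\infty$.
\end{Prop}

\begin{proof}
\textbf{Step 0: parameters.}
Let $F_j=(f_0\circ R^j)\otimes f_1\otimes\dots\otimes f_r$ and $\theta_j=\int F_j\,d\rho$. By mixing, $\theta_j\to0$ as $|j|\to\infty$. Replace $g^0$ by $R^jg^0$, where $j$ is the least index maximizing $|\theta_j|$. We may then assume that
\[
\gamma:=\tfrac12\min(|\theta_0|,|\theta_0-\theta_{-1}|)>0.
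\]
The replacement adds to $g^0$ an integer that does not depend on $P$. So it suffices to prove the assertion for the new joining with $\tau/2$ in place of $\tau$. Call $b\in\sB_P$ \emph{unmatched} if $|g^0-g^s|_b>\tau/2$ for all $s\ge1$. Fix $\sigma,\beta>0$. We will show that, with probability at least $1-\beta-o(1)$, fewer than $\sigma|\sB_P|$ moduli are unmatched.

Let $m$ be given by Corollary~\ref{list} for $\gamma$ and $\delta^{r+1}\beta/100$, and let $v=\lceil100m/\delta\rceil$. We will choose a large constant $K$ in Step 2, and then a small constant $\lambda>0$ in Step 3. Put
\[
z=P/K,\qquad \ell=\lfloor\lambda\tau\rfloor,\qquad \Lambda=4v\ell/\delta,\qquad M=\omega P^2.
\]
Here the integer $\omega=\omega(P)$ tends to infinity so slowly that $M^{1/4}=o(\tau)$, which is possible by \eqref{scales}. Note that $z\ge\ell\log\ell$ for large $P$.

We will use the following bound, which is uniform in $g$:
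\begin{equation}\label{sieve}
\parbox{0.84\textwidth}{an arithmetic progression with $n\ge\ell$ terms, whose difference is coprime to all $b\le z$, contains at least $(\delta-o(1))n$ points $x$ with $g+x\in C_z$.}
\end{equation}
Indeed, for fixed $w$ the moduli $b\le w$ leave $\delta_wn+O_w(1)$ terms. The others remove at most $n\sum_{b>w}1/b+B(z)$ terms, and $B(z)=o(\ell)$.

\medskip\noindent\textbf{Step 1: a small set determined by the small moduli.}
Let $a^s_i=f_s(R_z^ig^s)$ for $0\le s\le r$, and let $I_u=[u\ell,(u+1)\ell)$. Say that $u\in\Z$ is \emph{tuned} to $\jj\in[-\ell,\ell]^r$ if
\begin{equation}\label{tuned}
\Big|\frac1\ell\sum_{i\in I_u}a^0_i\prod_{s=1}^ra^s_{i+j_s}-\theta_0\Big|<\gamma.
\end{equation}
Call $u$ a \emph{break} if, for some $\jj$, all of $u-v,\dots,u-1$ are tuned to $\jj$, but $u+1$ is not. Define
\[
U=[0,M]\cap\{x^z_i(g^0): i\in I_u\text{ for some break }u\}.
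\]
This set depends only on the residues $g^s_b$ with $b\le z$ and $0\le s\le r$. We claim that
\begin{equation}\label{small}
\rho\big(|U|\le\delta M/8\big)\ge1-\beta\quad\text{for large }P.
\end{equation}

Call $u$ \emph{crowded} if it is tuned to more than $m$ vectors. Recall that $|\theta_0|\ge2\gamma$ and $\nu\le\delta^{-1}\nu_z$. By Corollary~\ref{list} and stationarity, each $u$ is crowded with probability at most $\delta\beta/100$. So, with probability at least $1-\beta$, at most a proportion $\delta/100$ of the $u\in[-v,M/\ell]$ are crowded. Assume that this is the case.

Only breaks in $[0,M/\ell]$ contribute to $U$. At most $(\delta/50+o(1))M/\ell$ of them have $v/2$ or more crowded indices among their $v$ predecessors. Every other break $u$, with its vector $\jj$, gives at least $v/2$ tuned pairs $(u',\jj)$ in which $u'$ is a predecessor that is not crowded. A given pair comes from at most two breaks, since the first index after $u'$ that is not tuned to $\jj$ is $u$ or $u+1$. So there are at most $(4m/v+o(1))M/\ell$ such breaks. Thus $|U|\le(3\delta/50+o(1))M$, which proves \eqref{small}.

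\medskip\noindent\textbf{Step 2: most large moduli mostly avoid $U$.}
First let $U\subset[0,M]$ be any fixed set with $|U|\le\delta M/8$. Let $U(b,h)$ be the number of its points congruent to $h$ modulo $b$. Let $k_b$ be the number of classes $h$ with $U(b,h)>\delta M/(4b)$. As $\sB$ is pairwise coprime, the fractions $a/b$ with $b\in\sB_P$ and $0<a<b$ are $(2P)^{-2}$-spaced modulo $1$. The large sieve inequality \cite{Mo} gives
\[
\sum_{b\in\sB_P}b\sum_{h\bmod b}\Big(U(b,h)-\frac{|U|}b\Big)^2\le(M+1+4P^2)|U|\le M^2.
\]
Therefore $\sum_bk_b/b\le64\delta^{-2}$.

Say that $U$ \emph{catches} $b$ if $b$ hits more than $\delta M/(4b)$ points of $U$ in $g^0$. Condition on $(g^0_b)_{b\le z}$. The residues $g^0_b$ with $b\in\sB_P$ remain independent and uniform on the non-zero classes. With $y=\lceil\sigma|\sB_P|/2\rceil$, the probability that $U$ catches at least $y$ moduli is at most
\[
(128\delta^{-2})^y/y!\le\exp(-c\sigma B(P)\log P)
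\]
for large $P$, where $c>0$ depends only on $\sB$.

Under the same conditioning, the random set of Step 1 belongs to a fixed list of at most
\[
z^{rB(z)}=\exp\big((rK^{-\alpha}+o(1))B(P)\log P\big)
\]
sets. Choose $K>1$ with $rK^{-\alpha}<c\sigma$, and sum over the sets of size at most $\delta M/8$ in this list. Together with \eqref{small}, this shows that with probability at least $1-\beta-o(1)$ the set $U$ of Step 1 catches fewer than $y$ moduli.

\medskip\noindent\textbf{Step 3: unmatched moduli give many isolated points outside $U$.}
Consider the pairs $(b,x)$ such that $b\in\sB_P$ hits $x\in[0,M]$ in $g^0$, and $g^0+x\in C_z$. By \eqref{sieve}, each $b$ lies in at least $3\delta M/(4b)$ pairs. Call a pair \emph{isolated} if, apart from this hit itself, no modulus larger than $z$ hits $[x-\Lambda,x+\Lambda]$ in any of $g^0,\dots,g^r$.

Let $b$ be unmatched and not caught. If $\lambda$ is small then $\Lambda<\tau/2$, so $b$ itself causes no further hit in this interval. If $b'\ne b$ and $z<b'\le\omega P/2$, then $bb'\le M$. By the Chinese Remainder Theorem and \eqref{rv}, such moduli $b'$ spoil at most
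\[
(r+1)(2\Lambda+1)\sum_{b'>z}\frac{2M}{bb'}\ll rvK\lambda\,\frac Mb
\]
of the pairs $(b,x)$. Choose $\lambda$ so small that this is at most $\delta M/(4b)$. Then at least $\delta M/(4b)$ pairs $(b,x)$ remain with $x\notin U$.

Taken over all such $b$, the remaining pairs have their points $x$ more than $\Lambda$ apart. So each hit by a modulus $b'>\omega P/2$ spoils at most two of them. The expected number of such hits in $[-M,2M]$ is $O(M\sum_{b'>\omega P/2}1/b')=o(M/\tau)$.

Consequently, outside an event of probability $\beta+o(1)$,
\begin{equation}\label{many}
\parbox{0.84\textwidth}{if at least $\sigma|\sB_P|$ moduli are unmatched, then there are $\gg\sigma M/\tau$ isolated pairs with $x\notin U$.}
\end{equation}

\medskip\noindent\textbf{Step 4: almost all isolated points lie in $U$.}
For $n\ge0$ let $i^s(n)=Z^z(g^s,x_n(g^s))$, so that $R^ng^s=R_z^{i^s(n)}g^s$. Write $W_n=[n-(v+4)\ell,n+(v+4)\ell]$. Call $n\ge(v+4)\ell$ \emph{good} if:
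\begin{enumerate}
\item[(i)] for every $s$, we have $|i^s(n)-\delta_zn/\delta|\le\ell/4$, and $|x_{n'}(g^s)-n'/\delta|\le\ell$ at both endpoints $n'$ of $W_n$;
\item[(ii)] on every interval of length $\ell$ in $W_n$, the orbit averages of $F_0$ and $F_{-1}$ differ from $\theta_0$ and $\theta_{-1}$, respectively, by less than $\gamma$.
\end{enumerate}
Condition (i) holds with probability $1-o(1)$ by Lemma~\ref{align}, because $M^{1/4}=o(\ell)$. So does (ii), by stationarity and the pointwise ergodic theorem. Hence the expected number of $n\in[0,2M]$ that are not good is $o(M)$.

For an isolated pair $(b,x)$ put $n_*=Z(g^0,x)$, so that $x_{n_*-1}(g^0)<x<x_{n_*}(g^0)$. By isolation and \eqref{sieve}, at least $\ell$ of the points $x_n(g^0)$ lie in $(x,x+\Lambda]$. So the intervals $[n_*,n_*+\ell)\subset[0,2M]$ of different isolated pairs are disjoint. The expected number of isolated pairs whose interval contains no good time is therefore $o(M/\ell)=o(M/\tau)$.

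Suppose that $n_0\in[n_*,n_*+\ell)$ is good. We show that $x\in U$. By (i), the point $x$ and all the points $x_n(g^s)$ with $n\in W_{n_0}$ lie in one interval of length at most $\Lambda$. By isolation, there are integers $h_s$ such that, for $n\in W_{n_0}$,
\[
i^s(n)=n+h_s\quad(s\ge1),\qquad
i^0(n)=\begin{cases}n+h_0,&n<n_*,\\ n+h_0+1,&n\ge n_*.\end{cases}
\]
Moreover, $x=x^z_{n_*+h_0}(g^0)$. Let $u$ be such that $n_*+h_0\in I_u$, and put $j_s=h_s-h_0$. By (i), $|j_s|\le\ell$.

Write $n=i-h_0$. For $i\in I_{u-v}\cup\dots\cup I_{u-1}$, the summand in \eqref{tuned} equals $F_0(R^ng^0,\dots,R^ng^r)$. For $i\in I_{u+1}$, it equals $F_{-1}(R^ng^0,\dots,R^ng^r)$. By (ii) and the choice of $\gamma$, the indices $u-v,\dots,u-1$ are tuned to $\jj$ and $u+1$ is not. So $u$ is a break and $x\in U$.

Thus the expected number of isolated pairs with $x\notin U$ is $o(M/\tau)$. Comparing this with \eqref{many} completes the proof.
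\end{proof}

\section{Self-joinings (proof of Theorem~\ref{A})}\label{s5}

\subsection{Slow drift}

Let $\rho$ be an ergodic self-joining of order two that is not the product measure, with coordinates $g,g'$. There are test functions $f,f'$ with $\theta:=\int f\otimes f'\,d\rho\ne0$, so Proposition~\ref{match} applies with $r=1$. Put $t_n=x_n(g')-x_n(g)$.

\begin{Lemma}\label{drift}
For every $\vep>0$, we have $\sup_{0\le n\le M}\rho(|t_n|>M^\vep)\to0$ as $M\to\infty$.
\end{Lemma}
\begin{proof}
Let $E_P$ be the event that $|g'-g|_b\le\tau(P)$ for more than half of the $b\in\sB_P$. We know that $\rho(E_P)\to1$. Suppose that both $(g,g')$ and $(R^ng,R^ng')$ lie in $E_P$. Then $|t_n|_b\le2\tau(P)$ for some $b>P$. Hence $|t_n|\le P/2$ implies $|t_n|\le2\tau(P)$.

Let $P_k=\lceil M^{2(1-\alpha/2)^k}\rceil$. For fixed $k$ and large $M$ we have $2\tau(P_k)\le P_{k+1}/2$. By Kac's formula $\int x_n\,d\nu=n/\delta$, so $|t_n|\le P_0/2$ with probability $1-o(1)$. Now apply the implication above with $P_0,P_1,\dots$ until $P_k\le M^\vep$. The number of steps does not depend on $M$ or $n$.
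\end{proof}

\subsection{From slow drift to congruences}

Let $\Xi(X,Y)$ be the set of non-zero frequencies \eqref{freq} with $d\le X$ and $|a|\le Y$.

\begin{Lemma}\label{quad}
The number of $(\xi_1,\dots,\xi_4)\in\Xi(X,Y)^4$ whose sum is an integer, while no two of them have an integer sum, is at most $Y^4X^{39\alpha/20+o(1)}$.
\end{Lemma}
\begin{proof}
Write $\xi_i=a_i/d_i$. No non-empty proper subsum of the $\xi_i$ is an integer. For non-empty $S\subset\{1,2,3,4\}$, let $e_S$ be the product of the $b\in\sB$ that divide $d_i$ exactly when $i\in S$. The character $e(\xi_ig)$ is non-trivial on the factor $\Z/b\Z$ exactly when $b\mid d_i$. So $e_S=1$ if $|S|=1$, and therefore $\prod_Se_S\le(d_1d_2d_3d_4)^{1/2}\le X^2$.

Fix the numerators $a_i$ and the value of the sum, in $O(Y^4)$ ways. If $e_S\le X^{1/20}$ for all ten sets $S$ of size $2$ or $3$, then $\prod_Se_S\le X^{3/2}$, and \eqref{rankin} applies.

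Otherwise fix such a set $S$ with $e_S>X^{1/20}$. The other factors have product at most $X^{39/20}$, so by \eqref{rankin} they can be chosen in $X^{39\alpha/20+o(1)}$ ways. They determine $\xi_i$ for $i\notin S$, and hence the non-zero number $\sum_{i\in S}\xi_i$. They also determine $e_S\sum_{i\in S}\xi_i$. So they determine $e_S$.
\end{proof}

\begin{Lemma}\label{integer}
Let $\zeta=\alpha/1000$. With $\rho$-probability tending to $1$ as $L\to\infty$, there is an integer $t$ with $|t|<L$ and $g'\equiv g+t\bmod b$ for all $b\in\sB$ with $b\le L^{\zeta/20}$.
\end{Lemma}
\begin{proof}
Let $M=L^{20}$ and $\Delta(x)=Z(g,x)-Z(g',x)$. If $x_{n-1}(g)<x\le x_n(g)$, then
\[
|\Delta(x)|\le|x-x_n(g')|\le|t_n|+x_n(g)-x_{n-1}(g).
\]
The gaps $x_n-x_{n-1}$ are identically distributed and integrable. So, by Lemma~\ref{drift}, the expected number of $x\in[0,2M]$ with $|\Delta(x)|>L^{\alpha/4}$ is $o(M)$.

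Put $X=L^{1+\zeta}$, $Y=L^{2\zeta}$ and $\Xi=\Xi(X,Y)$. With $c_\xi$ as in \eqref{fourier} for $z=\infty$, define the real function
\[
\Pi(x)=\sum_{\xi\in\Xi}w_\xi e(\xi x),\qquad w_\xi=c_\xi\big(e(\xi g)-e(\xi g')\big).
\]
By \eqref{coef}, $|w_\xi|\le1$. Both marginals of $\rho$ are at most $\delta^{-1}\PP$. So \eqref{rankin}, \eqref{coef} and $\alpha\le1/2$ give, for every $x\geq0$,
\[
\int|\Delta(x+L)-\Delta(x)-\Pi(x)|^2\,d\rho\ll\sum_{d\in\sD,\ d>X}\frac Ld+\frac{D(X)}Y\le L^{\alpha-\zeta/2+o(1)}.
\]
Hence, with probability tending to $1$,
\begin{equation}\label{flat}
\Pi(x)^2\le L^{\alpha-\zeta/3}\quad\text{for all but }M/100\text{ of the }x\in[0,M).
\end{equation}
The rest of the proof is deterministic. We assume \eqref{flat}.

Let $V=\sum_{\xi\in\Xi}|w_\xi|^2$. We have $|\Xi|\le L^2$. A sum of at most four elements of $\Xi$ is either an integer or at distance at least $L^{-5}$ from $\Z$. So the non-integer sums contribute $O(L^{13}/M)$ to the second and fourth moments of $\Pi$ on $[0,M)$. By Lemma~\ref{quad},
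\[
\frac1M\sum_{0\le x<M}\Pi(x)^2=V+o(1),\qquad \frac1M\sum_{0\le x<M}\Pi(x)^4\le3V^2+L^{1.97\alpha}.
\]
Suppose that $V\ge L^{\alpha-\zeta/4}$. Then the fourth moment is at most $4V^2$. By the Paley--Zygmund inequality, $\Pi(x)^2\ge V/3$ for at least $M/20$ values of $x$, which contradicts \eqref{flat}. So $V<L^{\alpha-\zeta/4}$.

Let $y=L^{\zeta/20}$. Call $d\in\sD\cap(2L,4yL]$ bad if $|g'-g|_d\ge L$. For a bad $d$ we have $1/d\in\Xi$ and $|c_{1/d}|\gg L/d$, so $|w_{1/d}|\gg(L/d)^2\gg y^{-2}$. Thus the number of bad $d$ is $O(y^4V)=o(B(L))$. Each of them is divisible by at most one element of $\sB$ larger than $2L$.

It follows that some $b_0\in\sB\cap(2L,4L]$ divides no bad $d$. Then $g'-g$ is congruent to an integer in $(-L,L)$ modulo $b_0$, and also modulo $b_0b$ for each $b\le y$. All these integers are congruent modulo $b_0>2L$, so they are equal. Their common value is the required $t$.
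\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{A}]
\textbf{Order two.}
Let $\rho$ be as above, let $\ell$ be a large integer, and put $z=\ell^4$. Apply Lemma~\ref{integer} twice, with $L=\lceil z^{20/\zeta}\rceil$ and with $L=\ell$. The two integers obtained are congruent modulo the product of all $b\le\ell^{\zeta/20}$. This product exceeds every fixed power of $\ell$, so the two integers are equal. Thus, with probability tending to $1$,
\begin{equation}\label{cong}
g'\equiv g+t\bmod b\ \text{ for all }b\le z,\quad\text{for some integer }t\text{ with }|t|<\ell.
\end{equation}

By \eqref{rv} and $\alpha\le1/2$, with probability tending to $1$ no modulus larger than $z$ hits $[-2\ell^{3/2},2\ell^{3/2}]$ in $g$ or in $g'$, and $x_\ell(g')\le\ell^{3/2}$. In that case \eqref{cong} shows that, for $|x|\le\ell^{3/2}$, we have $g'+x\in C$ if and only if $g+t+x\in C$. So $t=x_j(g)$ for some $|j|\le\ell$, and $f'(R^ng')=f'(R^{n+j}g)$ for $0\le n<\ell$. By the ergodic theorem for $\rho$, with probability tending to $1$,
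\[
\Big|\sum_{0\le n<\ell}f(R^ng)f'(R^{n+j}g)\Big|>|\theta|\ell/2.
\]

Now apply Proposition~\ref{decor} to $R$ itself, with $w\equiv1$ and $\beta=1/4$. It gives $J$, independent of $\ell$, such that $|j|<J$ with probability at least $3/4-o(1)$. Hence, for large $\ell$, the event
\[
\{\text{there is }|j|<J\text{ with }g'_b=(R^jg)_b\text{ for all }b\le\ell^4\}
\]
has probability at least $1/2$. These events decrease with $\ell$. So for some $j$ the invariant set $\{g'=R^jg\}$ has positive measure. By ergodicity, $\rho$ is off-diagonal.

\medskip\noindent\textbf{Higher orders.}
Let $\rho$ be an ergodic self-joining of any order. Each of its two-dimensional marginals is ergodic, so it is off-diagonal or the product measure. Being joined off-diagonally is an equivalence relation on the coordinates. Keep one coordinate from each class. These coordinates are pairwise independent, and we have to show that they are independent.

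If they are not, let $g^0,\dots,g^r$ be a minimal dependent subfamily. All its proper subfamilies are independent, so $\int f_0\otimes\dots\otimes f_r\,d\rho\ne0$ for some test functions. Therefore Proposition~\ref{match} applies. But pairwise independence gives, for every $b\in\sB_P$,
\[
\rho\Big(\min_{1\le s\le r}|g^0-g^s|_b\le\tau(P)\Big)\ll\frac{r\tau(P)}P=\frac r{B(P)}\to0.
\]
This is a contradiction.
\end{proof}

\section{Remarks on number theory (proof of Theorem~\ref{C})}\label{s6}

Let $S$ be the shift on the compact space $(\N\cup\{\infty\})^\Z$. Let $\overline\nu$ be the law of $(x_{n+1}(g)-x_n(g))_{n\in\Z}$ under $\nu$, so that $(S,\overline\nu)$ is isomorphic to $R$. Since $\eta$ is generic for the Mirsky measure, each finite word occurs in $q=(q_j)$ with frequency equal to its $\overline\nu$-probability. So $q$, extended arbitrarily to $j\le0$, is generic for $\overline\nu$.

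It is also generic for $\overline\nu$ under $S^a$, for every $a\ge1$. Indeed, a limit of the empirical measures along the multiples of $a$ is $S^a$-invariant and at most $a\overline\nu$, and $R^a$ is ergodic by Theorem~\ref{B}.

\begin{proof}[Proof of Theorem~\ref{C}]
Every limit of the empirical measures of $(S^{aj}q,S^{a'j}q)$ is a joining of $R^a$ and $R^{a'}$. By Corollary~\ref{prime}, it is the product measure. Local statistics come from bounded functions that are continuous $\overline\nu$-almost everywhere, so (a) follows. The same argument with Theorem~\ref{B} gives (c).

For (b) we use the criterion of K\'atai \cite{Ka}, see also \cite{BSZ}. It states that if $(c_j)$ is a bounded real sequence with $\sum_{j\le N}c_{pj}c_{p'j}=o(N)$ for all distinct primes $p,p'$, then $\sum_{j\le N}u(j)c_j=o(N)$ for every multiplicative $u$ with $|u|\le1$. By (a), it applies to $c_j=\phi(j)-\overline\phi$.

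Together with the Prime Number Theorem, this gives $\sum_{j\le N}\mu(j)\min(q_j,k)=o(N)$ for each $k$. Finally, $n_j\sim j/\delta$, so
\[
\frac1N\sum_{j\le N}\big(q_j-\min(q_j,k)\big)\to\frac1\delta-\int\min(x_1,k)\,d\nu.
\]
By Kac's formula, the right-hand side tends to $0$ as $k\to\infty$. This proves the last assertion of (b).
\end{proof}

\end{document}
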